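\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Rankin--Selberg problem for almost all cusp forms}
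\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the error term in the sum of $\lambda_\phi(n)^2$ over $n\le X$, where $\phi$ is a holomorphic or Maass cusp form whose weight or spectral parameter is at most $X^{1/12}$. We prove that the bound $X^{1/2+\eps}$ predicted by the Lindel\"of hypothesis holds for almost all of these forms, and that the bound $X^{5/9+\eps}$ holds uniformly for all of them.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a Hecke cusp form for $\SL(2,\Z)$, holomorphic or Maass, with Hecke eigenvalues $\lambda_\phi(n)$. The Rankin--Selberg problem concerns the size of
\[
 \Delta_2(X,\phi):=\sum_{n\le X}\lambda_\phi(n)^2-\frac{L(1,\Sym^2\phi)}{\zeta(2)}X .
\]
The classical bound of Rankin \cite{Rankin} and Selberg \cite{Selberg} is $O_\phi(X^{3/5})$. Huang \cite{H1} was the first to lower the exponent, by any $\delta<1/560$. The range was extended to $\delta<6/1085$ by Pal \cite{Pal} and to $\delta<3/305$ by Huang \cite{H2}. Dasgupta--Leung--Young \cite{DLY}, building on Aggarwal--Leung--Munshi \cite{ALM}, then obtained $O_\phi(X^{4/7+\eps})$. In all of these results $\phi$ is fixed. The Lindel\"of hypothesis would give the exponent $1/2$.

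In this paper we let $\phi$ vary, and we reach the exponent $1/2$ on average over a small family. Let $\cH(K)$ be the set of normalized Hecke cusp forms which are holomorphic of weight $k\le K$, or Maass with $1+|t_\phi|\le K$. For $K\ge12$ it has $\asymp K^2$ elements.

\begin{theorem}\label{thm:mean}
For $1\le K\le X^{1/12}$ we have
\begin{equation}\label{eq:mean}
 \frac1{K^2}\sum_{\phi\in\cH(K)}|\Delta_2(X,\phi)|^2\ll_\eps X^{1+\eps}+X^{10/9+\eps}K^{-16/9}.
\end{equation}
Moreover, every $\phi\in\cH(X^{1/12})$ satisfies
\begin{equation}\label{eq:unif}
 \Delta_2(X,\phi)\ll_\eps X^{5/9+\eps},
\end{equation}
with an implied constant independent of $\phi$.
\end{theorem}

Thus the exponent of the root mean square falls from $5/9$ to $1/2$ as $K$ grows to $X^{1/16}$. If $X^{1/16}\le K\le X^{1/12}$, then
\[
 |\Delta_2(X,\phi)|\le X^{1/2+\eps}\qquad\text{for all but $O_\eps(K^2X^{-\eps})$ forms }\phi\in\cH(K).
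\]

Kim \cite{Kim} used the Petersson formula to study a short interval variance of $\lambda_\phi(n)^2$ on average over $\phi$. For $K=X^{1/16}$ we meet sums of $\lambda_\phi(n^2)$ of length $K^{12}$, far beyond the reach of the symmetric square large sieve of \cite{Young}. We therefore average over the $\GL(3)$ spectrum, by Bessel's inequality for a Poincar\'e series; see \cite{BB} for the $\GL(3)$ large sieve with arbitrary coefficients. We write the relevant sum as a period of a test vector, thicken the period, and count the overlaps. Thickening of periods is an idea of Bernstein--Reznikov \cite{BR} and Venkatesh \cite{V}, and a cube root scale like ours occurs in \cite{BR}. The use of a bump function in the Kirillov model as an almost invariant vector follows Jana--Nelson \cite{JN}. Our bump function is anisotropic, and a single choice serves the whole family.

\begin{remark}
We do not reach the exponent $1/2$ for each individual form. The method stops at $5/9$, when the thickened orbit fills the quotient. To go further one would need cancellation among the overlaps in \S\ref{sec:generic}, which we estimate in absolute value.
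\end{remark}

Let $\lambda_{\phi\times\phi}(n)$ be the Dirichlet coefficients of
\[
 L(s,\phi\times\phi)=\zeta(2s)\sum_{n\ge1}\lambda_\phi(n)^2n^{-s}=\zeta(s)L(s,\Sym^2\phi),
\]
and put $\Delta(X,\phi):=\sum_{n\le X}\lambda_{\phi\times\phi}(n)-L(1,\Sym^2\phi)X$. For this error term we save a power in the number of exceptions.

\begin{theorem}\label{thm:density}
For $1/2\le\sigma\le5/9$ we have
\[
 \#\{\phi\in\cH(X^{1/12}):|\Delta(X,\phi)|>X^{\sigma+\eps}\}\ll_\eps X^{(5-9\sigma)/4}.
\]
In particular, $|\Delta(X,\phi)|\le X^{1/2+\eps}$ for all but $O_\eps(X^{1/8})$ of the $\asymp X^{1/6}$ forms in $\cH(X^{1/12})$.
\end{theorem}

Neither theorem assumes the Ramanujan conjecture.

\medskip
The paper is arranged as follows. In \S\ref{sec:prelim} we collect facts on $L$-functions, construct the test vector, and prove some lemmas on oscillatory sums. In \S\ref{sec:proof} we deduce both theorems from a mean square estimate, which is proved in \S\ref{sec:balanced}.

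\medskip
\textbf{Notation.} The small positive number $\eps$ may change from line to line. A quantity is \emph{negligible} if it is $O_j(T^{-j})$ for every $j$; all parameters will be at most a fixed power of $T$. We write $e(x)=e^{2\pi ix}$, $\hat f(z)=\int f(w)e(-zw)\dd w$, $\check f(z)=\hat f(-z)$, and $\tilde f$ for the Mellin transform.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cusp forms and $L$-functions}

Let $\phi\in\cH(K)$. By \cite{GJ}, $\Pi_\phi=\Sym^2\phi$ is a self-dual cuspidal representation of $\operatorname{PGL}(3)$, unramified at all primes. Distinct $\phi$ have distinct lifts \cite[Theorem 4.1.2]{Ram}. Let $A_\phi(m_1,m_2)$ be the Fourier coefficients of $\Pi_\phi$. Then
\[
 A_\phi(m):=A_\phi(1,m)=\sum_{d^2n=m}\lambda_\phi(n^2)\in\R,\qquad \lambda_{\phi\times\phi}(n)=\sum_{\ell m=n}A_\phi(m).
\]
The infinitesimal character $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ is $(k-1,0,1-k)$ or $(2it_\phi,0,-2it_\phi)$. So $\alpha_j\ll K$, and $L(s,\Sym^2\phi)$ has conductor $O((1+|t|)(K+|t|)^2)$ at height $t$. By Li \cite{Li},
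\begin{equation}\label{eq:Li}
 \sum_{m\le M}A_\phi(m)^2\ll M(MK)^\eps,\qquad L(1,\Sym^2\phi)+L(1,\Pi_\phi,\Ad)\ll K^\eps .
\end{equation}

\begin{lemma}\label{lem:mv}
For $\phi\in\cH(K)$, $T\ge1$ and $\sigma\in\{1/4,1/2\}$ we have
\begin{equation}\label{eq:mv1}
 \int_{-T}^T|L(\sigma+it,\phi\times\phi)|^2\dd t\ll (T(T+K))^{2-2\sigma+\eps}.
\end{equation}
For $1\le T\le K$ we have
\begin{equation}\label{eq:mv2}
 \sum_{\phi\in\cH(K)}\int_{-T}^T|L(1/2+it,\phi\times\phi)|^2\dd t\ll K^{2+\eps}T^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $M=T(T+K)$. The approximate functional equation \cite[Theorem 5.3]{IK} gives two sums of length $M^{1+\eps}$, the second with a factor $O(M^{1-2\sigma})$. By \eqref{eq:Li} and the mean value theorem for Dirichlet polynomials, their mean squares are $O(M^{2-2\sigma+\eps})$ and $O(M^{2-4\sigma+\eps}(T+M^{2\sigma}))$. This gives \eqref{eq:mv1}.

For $|t|\le K$, the approximate functional equation and Mellin inversion bound the value $|L(1/2+it,\Sym^2\phi)|$ by an average of sums $|\sum_{n\le M}a_n\lambda_\phi(n^2)|$. Here $M=K^{1+\eps}(1+|t|)^{1/2}$, and $a_n\ll K^\eps n^{-1/2}$ does not depend on $\phi$. The spectral large sieve \cite[Theorem 2]{DI} and \eqref{eq:Li} show that the sum of the squares over $\cH(K)$ is $O(K^\eps(K^2+M^2))$. Multiplying by $|\zeta(1/2+it)|^2$ and integrating, we get \eqref{eq:mv2}.
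\end{proof}

\subsection{Whittaker functions}

Let $G=\SL_3(\R)\cong\operatorname{PGL}_3(\R)$ and $\Gamma=\SL_3(\Z)$. Let $N\subset G$ and $N_2\subset\GL_2$ be the upper unipotent subgroups, and embed $\GL_2$ in the upper left corner. Whittaker functions satisfy $\cW(ng)=e(n_{12}+n_{23})\cW(g)$. We use three standard facts.

First, every smooth function on $\GL_2(\R)$ with this left equivariance under $N_2(\R)$, and with compact support modulo $N_2(\R)$, is the restriction of the Whittaker function $\cW$ of a smooth vector in the archimedean component of $\Pi_\phi$ (\cite[Proposition 5]{Jac}; see also \cite{JN}). Second, the corresponding cusp form on $\Gamma\backslash G$ is
\begin{equation}\label{eq:four}
 F(g)=\sum_{\gamma\in N_2(\Z)\backslash\GL_2(\Z)}\ \sum_{m_1,m_2\ge1}\frac{A_\phi(m_1,m_2)}{m_1m_2}\cW\big(\diag(m_1m_2,m_1,1)\gamma g\big).
\end{equation}
Third, by Rankin--Selberg theory \cite{JS,LM}, there is an absolute constant $c$ such that
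\begin{equation}\label{eq:norm}
 \|F\|_{L^2(\Gamma\backslash G)}^2=c\,L(1,\Pi_\phi,\Ad)\int_{N_2(\R)\backslash\GL_2(\R)}|\cW(g)|^2\dd g .
\end{equation}

Fix $U,U_0\in C_c^\infty(\R)$, and let $\nu\ge1$. Let $F_\phi$ be the cusp form for which
\begin{equation}\label{eq:vector}
 \cW\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}p&0\\r&q\end{pmatrix}\right)
 =e(x)\,U(\log q)\,U\big(\nu\log(p/q^2)\big)\,U_0(\nu^3r)\qquad(p,q>0),
\end{equation}
and $\cW=0$ on the rest of $\GL_2(\R)$. With $E_{ij}$ the matrix units, put
\[
 \sD_1=\nu^{-2}(E_{21}+E_{32}),\qquad \sD_2=\nu^{-3}E_{21},\qquad \sD_3=\nu^{-3}E_{31}.
\]

\begin{lemma}\label{lem:vector}
Let $\phi\in\cH(\nu)$, and let $\sD$ be a product of at most three of the $\sD_j$. Then $\|\sD F_\phi\|^2\ll\nu^{-4+\eps}$.
\end{lemma}

\begin{proof}
Put $\tau=2\pi i$ and $H_j=E_{jj}+j-2$. Write $\mathsf A\equiv\mathsf B$ if $\mathsf A\cW(1)=\mathsf B\cW(1)$ for all $\cW$ in the Whittaker model. This relation is stable under right multiplication, and $E_{12}\equiv E_{23}\equiv\tau$, $E_{13}\equiv0$. The row determinant of the matrix $(E_{ij}+(z+i-2)\delta_{ij})$ is the Capelli element \cite[\S7.1]{Molev}, which acts by the scalar $\prod_j(z+\alpha_j)$. Expanding it, we get
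\[
 \prod_j(z+H_j)-\tau E_{32}(z+H_1)-\tau E_{21}(z+H_3)+\tau^2E_{31}\equiv\prod_j(z+\alpha_j).
\]
Let $e_2,e_3$ be the elementary symmetric polynomials and $\mathsf Q=e_2(H)-e_2(\alpha)$. Comparing the coefficients of $z$ and $1$ gives
\begin{equation}\label{eq:toda}
 \tau E_{32}\equiv-\tau E_{21}+\mathsf Q,\qquad
 \tau^2E_{31}\equiv\tau E_{21}(H_3-H_1)+\mathsf QH_1+e_3(\alpha)-e_3(H).
\end{equation}

Let $g=\left(\begin{smallmatrix}p&0\\r&q\end{smallmatrix}\right)$. Write $\mathsf A^\flat\cW(g)$ for the value at $1$ of $\mathsf A$ applied to the right translate $\cW(\,\cdot\,g)$. The map $\mathsf A\mapsto\mathsf A^\flat$ reverses products, and
\[
 E_{11}^\flat=p\partial_p,\qquad E_{22}^\flat=q\partial_q+r\partial_r,\qquad E_{33}^\flat=-E_{11}^\flat-E_{22}^\flat,\qquad E_{21}^\flat=p\partial_r .
\]
By \eqref{eq:toda}, $E_{31}^\flat$ and $E_{32}^\flat$ are also differential operators in $p,q,r$. Computing $\Ad(g)E_{ij}$, we find that the Lie algebra acts at $g$ by
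\begin{equation}\label{eq:act}
 E_{21}=q\partial_r,\qquad E_{31}=\frac1pE_{31}^\flat,\qquad E_{32}=\frac1qE_{32}^\flat-\frac r{pq}E_{31}^\flat .
\end{equation}

Now use the coordinates $q$, $s=\nu\log(p/q^2)$, $t=\nu^3r$, in which \eqref{eq:vector} is a fixed bump function. Call a differential operator \emph{tame} if its coefficients and their derivatives are $O(1)$ on the support of that function. The operators $\nu^{-1}H_j^\flat$, $\nu^{-2}\mathsf Q^\flat$ and $\nu^{-3}E_{21}^\flat$ are tame. So is $(H_1-H_3)^\flat=q\partial_q+t\partial_t-2$, in which $\partial_s$ has cancelled. By \eqref{eq:toda} and $\alpha_j\ll\nu$, the operator $\nu^{-3}E_{31}^\flat$ is tame. Hence $\sD_2$ and $\sD_3$ are tame. Also
\[
 E_{21}+E_{32}=\nu^3q(1-e^{s/\nu})\partial_t+\frac{\mathsf Q^\flat}{\tau q}-\frac{t}{pq}\nu^{-3}E_{31}^\flat ,
\]
so $\sD_1$ is tame. It follows that $\sD\cW$ is $O(1)$ on the support of \eqref{eq:vector} and vanishes on the rest of $\GL_2(\R)$. This support has measure $O(\nu^{-4})$ for the quotient measure $\dd p\,\dd q\,\dd r/(p^2|q|)$. We conclude by \eqref{eq:Li} and \eqref{eq:norm}.
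\end{proof}

\subsection{Oscillatory integrals}

Call $V$ \emph{inert} if it is supported in a fixed compact subset of $(0,\infty)^2$ and its derivatives of order $j\ge0$ are $O_j(T^{(j+1)\eps})$. A \emph{wave} of size $(R,H)$ and type $(\kappa_1,\kappa_2)$ is a function
\[
 f(r,w)=V\Big(\frac rR,\frac wH\Big)r^{iu_1}w^{iu_2}e\Big(\Theta\Big(\frac rR\Big)^{\kappa_1}\Big(\frac wH\Big)^{\kappa_2}\Big),
\]
with $V$ inert, $|\Theta|\asymp T$, and real $u_1,u_2\ll T^{2/5}$.

\begin{lemma}\label{lem:wave}
If $\kappa_2\ne0,1$, then for a suitable sign and every $j$,
\[
 \int f(r,w)e(-zw)\dd w=HT^{-1/2}g(r,\pm z)+O_j\big(HT^{-j}(1+|z|H/T)^{-j}\big),
\]
where $g$ is a wave of size $(R,T/H)$ and type $\big(\frac{\kappa_1}{1-\kappa_2},\frac{-\kappa_2}{1-\kappa_2}\big)$. The same holds with the two variables interchanged.
\end{lemma}

\begin{proof}
By integration by parts \cite[Lemma 8.1]{BKY}, we may assume that $z$ has the sign of $\Theta\kappa_2$ and that $|z|\asymp T/H$. The phase $\Theta(r/R)^{\kappa_1}(w/H)^{\kappa_2}-zw$ is stationary at a point $w_0$ which is a monomial in $r$ and $|z|$. Put $\Lambda=zw_0/\kappa_2$. This is a monomial of size $T$ with the stated exponents. Substituting $w=w_0x$, we obtain
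\[
 r^{iu_1}w_0^{1+iu_2}e((1-\kappa_2)\Lambda)\int V\Big(\frac rR,\frac{w_0x}H\Big)x^{iu_2}e\big(\Lambda(x^{\kappa_2}-1-\kappa_2(x-1))\big)\dd x .
\]
Integration by parts lets us restrict smoothly to $|x-1|\le T^{-1/2+\eps}$. There the last phase is $O(T^{2\eps})$, so the integral is $T^{-1/2}$ times an inert function of $(r/R,|z|H/T)$.
\end{proof}

\subsection{Waves near Farey fractions}

The next lemma is of the kind studied by Fouvry--Iwaniec \cite{FI}. We derive it from their Lemma 1, which says that for fixed $\beta\neq0$ the number of integers $a,a'\asymp A$ and $b,b'\asymp B$ with $|a'/a-(b/b')^\beta|\le\delta$ is $O(AB\log(2AB)+\delta A^2B^2)$.

\begin{lemma}\label{lem:spacing}
Fix $\kappa\ne0,1$. Let $Z\ge1$ and $1\le J\ll R^{1/2}$. The number of integers $r_1,\dots,r_4\asymp R$ with
\[
 0<|r_1-r_2|,|r_3-r_4|\le J,\qquad |r_1^\kappa-r_2^\kappa-r_3^\kappa+r_4^\kappa|\le ZR^{\kappa-2}
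\]
is $O(Z^2R^{1+\eps}J)$.
\end{lemma}

\begin{proof}
The claim is trivial if $Z\gg R$. Otherwise $b=r_1-r_2$ and $b'=r_3-r_4$ have the same sign and size, say $b,b'\asymp B\le J$. Put $m=r_1+r_2$, $m'=r_3+r_4$ and $\vartheta=(b/b')^{1/(\kappa-1)}$. Taylor expansion and $B^5\ll R^3$ give, for a constant $c$ depending on $\kappa$,
\[
 m'+cb'^2/m'=\vartheta(m+cb^2/m)+O(Z/B).
\]
Divide the range of $m$ into $O(R/M)$ intervals of length $M=\min(R,R^2/B^3)$, and note that $M\gg B$. Two solutions with the same $b,b'$ and with $m$ in the same interval differ by a pair $(a,a')$ with $|a|\le M$ and $a'-\vartheta a\ll Z/B$. There are $O(Z^2B^2)$ such quadruples $(a,a',b,b')$ with $a\ll Z$. By the result just quoted, there are $O(ZBMR^\eps)$ others. Multiply by $R/M$ and sum over dyadic $B$.
\end{proof}

Let $\cN_{Q,\delta}(w)$ be the number of reduced fractions $v/k$ with $k\le Q$ and $|w-v/k|\le\delta$. It is even and has period $1$.

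\begin{lemma}\label{lem:farey}
Let $f$ be a wave of size $(R,H)$ with $\kappa_1\ne0,1$ and $\kappa_2\ne0$. Suppose that $R\le T^{1/2}$, $1\le H\le T$ and $\delta\gg HT^{-3/4}$. Then
\[
 \int\Big|\sum_{r\in\Z}f(r,w)\Big|^2\cN_{Q,\delta}(w)\dd w\ll T^\eps RH\big(Q^2\delta+Q(H/T)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Choose a Schwartz function $\chi\ge\mathbf 1_{[-1,1]}$ with $\hat\chi$ supported in $[-1,1]$. By Poisson summation,
\[
 \cN_{Q,\delta}(w)\le\sum_{k\le Q}\sum_{v\in\Z}\chi\Big(\frac{w-v/k}{\delta}\Big)=\sum_{|n|\le1/\delta}c_ne(nw),\qquad c_n=\delta\hat\chi(\delta n)\sum_{k\le Q,\ k\mid n}k .
\]
Thus $c_0\ll Q^2\delta$ and $\sum_{n\ne0}|c_n|^2\ll T^\eps Q^2\delta$. Insert this majorant and open the square. The terms $r=r'$ contribute $O(T^\eps RHQ^2\delta)$.

For $r\ne r'$, the phase of $f(r,w)\overline{f(r',w)}$ has derivative of size $T|r-r'|/(RH)\ge T^{1/2}/H$. Its integral against $e(nw)$ is therefore negligible unless $n\ne0$ and $|r-r'|\le J$, where $J\asymp RH/(T\delta)\ll R^{1/2}$. Let
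\[
 \mathcal G(w)=\sum_{0<|r-r'|\le J}f(r,w)\overline{f(r',w)}.
\]
Since $T\ge R^2$, integration by parts and Lemma \ref{lem:spacing} give $\int|\mathcal G|^2\ll T^\eps HRJ$. By the Cauchy--Schwarz inequality, the remaining terms contribute
\[
 \ll T^\eps(HRJ)^{1/2}(HQ^2\delta)^{1/2}\ll T^\eps RHQ(H/T)^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:mean} and \ref{thm:density}}\label{sec:proof}

Let $K\le X^{1/12}$, $\phi\in\cH(K)$ and $X^{1/4}\le T_1\le T_0\le X$. Put $\mu_d=\mu(d)$ for Theorem \ref{thm:mean}, and $\mu_d=\mathbf 1_{d=1}$ for Theorem \ref{thm:density}. The sequence $\sum_{d^2m=n}\mu_d\lambda_{\phi\times\phi}(m)$ is then $\lambda_\phi(n)^2$ or $\lambda_{\phi\times\phi}(n)$, and it is nonnegative. Write $\Delta^*_\phi$ for the corresponding error term.

Let $\rho\ge0$ be smooth with integral $1$, supported in $[0,1]$ or in $[-1,0]$, and put $W(x)=\int_{-\infty}^{T_0(1-x)}\rho(u)\dd u$. The two choices give a minorant and a majorant of $\mathbf 1_{x\le1}$, and $\tilde W(1)=1+O(1/T_0)$. Hence
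\begin{equation}\label{eq:smooth}
 \Delta_\phi^*\ll\max_\rho|E_\phi|+X^\eps(X/T_0+X^{1/2}),
\end{equation}
where
\[
 E_\phi=\sum_{d\le\sqrt{2X}}\mu_d\Big(\sum_m\lambda_{\phi\times\phi}(m)W\Big(\frac{md^2}X\Big)-L(1,\Sym^2\phi)\tilde W(1)\frac X{d^2}\Big).
\]
Fix a smooth $\omega\geq0$ supported in $[1/2,2]$ with $\sum_{j\ge0}\omega(x/2^j)=1$ for $x\ge1$. A dyadic decomposition of the Fourier transform of $W'$ gives
\[
 W(x)=W_1(x)+2\Re\sum_{T=2^jT_1,\ j\geq0}\check\psi_T(T(1-x)),\qquad \psi_T(\tau)=\frac{\omega(\tau)\hat\rho(T\tau/T_0)}{2\pi i\tau}.
\]
Here $W_1(x)=\int_{-\infty}^{T_1(1-x)}\rho_1(u)\dd u$, with $\rho_1$ in a bounded set of Schwartz functions. The terms with $T>T_0X^\eps$ are negligible, and so is $\tilde W_1(1)-\tilde W(1)$. Let $E_\phi^{\rm low}$ be $E_\phi$ with $W_1$ in place of $W$. Up to a negligible error,
\begin{equation}\label{eq:decomp}
 E_\phi=E_\phi^{\rm low}+2\Re\sum_{d\le\sqrt{2X}}\mu_d\sum_{\substack{T_1\le T\le T_0X^\eps\\ T\text{ dyadic}}}\ \sum_{\substack{1\le L\le4X/d^2\\L\text{ dyadic}}}S_\phi(X/d^2,T,L),
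\end{equation}
where, with $\psi=\psi_T$,
\[
 S_\phi(Y,T,L):=\sum_{\ell\ge1}\omega\Big(\frac\ell L\Big)\sum_{m\ge1}A_\phi(m)\,\check\psi\Big(T\Big(1-\frac{\ell m}Y\Big)\Big).
\]

\begin{proposition}\label{prop:low}
We have $E_\phi^{\rm low}\ll X^\eps(X^{1/4}T_1+X^{1/2}B_\phi)$, where $0\le B_\phi\ll K^{1/2}$ and $\sum_{\phi\in\cH(K)}B_\phi^2\ll K^2$. If $\mu_d=\mathbf 1_{d=1}$, we may take $B_\phi=0$.
\end{proposition}

\begin{proposition}\label{prop:S}
Let $\psi$ be supported in $[1/2,2]$ with all derivatives $O(1)$. Let $1/2\le Y\le T^4$ and $1\le L\le4Y$. Put $S_\phi=S_\phi(Y,T,L)$, $h=Y/(LT)$ and $h^*=T/h$.
\begin{itemize}
\item[(i)] If $\phi\in\cH(T)$, then $|S_\phi|^2\ll T^\eps Y(1+\min(h,h^*))$, and $S_\phi$ is negligible for $L>T^{1+\eps}$.
\item[(ii)] Fix $\eta>0$. If $\min(h,h^*)\ge T^\eta$ and $T^{1/4}\le\nu\le T^{1/3}$, then
\[
 \sum_{\phi\in\cH(\nu)}|S_\phi|^2\ll_{\eta,\eps} Y\nu^5T^{-1+\eps}.
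\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of the theorems, assuming Propositions \ref{prop:low} and \ref{prop:S}]
Take $\eta$ small. By Proposition \ref{prop:S}\,(i), the terms of \eqref{eq:decomp} with $\min(h,h^*)<T^\eta$ or $L>T^{1+\eta}$ contribute $O(X^{1/2+\eps})$. Let $E'_\phi$ be the sum of the other terms. We apply part (ii) with $\nu=\max(K,T^{1/4})$, which is allowed since $K^3\le X^{1/4}\le T$. Minkowski's inequality gives
\begin{equation}\label{eq:E'}
 \sum_{\phi\in\cH(K)}|E'_\phi|^2\ll X^{1+\eps}\big(T_0^{1/4}+K^5/T_1\big).
\end{equation}
By \eqref{eq:smooth} and Proposition \ref{prop:low},
\[
 \Delta_\phi^*\ll\max_\rho|E'_\phi|+X^\eps\big(X/T_0+X^{1/4}T_1+X^{1/2}B_\phi\big).
\]

The choice $T_1=X^{1/4}$, $T_0=(XK^2)^{4/9}$ gives \eqref{eq:mean}. The choice $K=X^{1/12}$, $T_1=X^{11/36}$, $T_0=X^{4/9}$, with only one term kept in \eqref{eq:E'}, gives \eqref{eq:unif}.

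For Theorem \ref{thm:density}, take $K=X^{1/12}$, $T_1=X^{1/4}$ and $T_0=X^{1-\sigma}$. Now $Y=X$, and each term of $E'_\phi$ has $T^\eta\le h^*=LT^2/X\le T^{3+\eta}/X$. So $T\ge X^{1/3}$ and $\nu=T^{1/4}$, and the term $K^5/T_1$ may be omitted from \eqref{eq:E'}. Since $\Delta_\phi^*\ll\max_\rho|E'_\phi|+X^{\sigma+\eps/2}$, the number of exceptions is $O(X^{1-2\sigma}T_0^{1/4})=O(X^{(5-9\sigma)/4})$.
\end{proof}

\subsection{The low frequencies}

We prove Proposition \ref{prop:low}. By Mellin inversion,
\[
 E_\phi^{\rm low}=\frac1{2\pi i}\int_{(1/2)}\Big(\sum_{d\le\sqrt{2X}}\frac{\mu_d}{d^{2s}}\Big)L(s,\phi\times\phi)X^s\tilde W_1(s)\dd s .
\]
For $1/4\le\Re s\le2$ we have $\tilde W_1(s)\ll_j|s|^{-1}(1+|s|/T_1)^{-j}$. So we need only consider dyadic ranges $1+|t|\asymp T$ with $T\le T_1X^\eps$.

For the part $d\le T_1$, we first move the contour to $\Re s=1/4$. There the integral of the square of the $d$-sum is $O(T_1X^\eps)$. By the Cauchy--Schwarz inequality and \eqref{eq:mv1}, each range contributes
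\[
 \ll X^{1/4+\eps}T^{-1}T_1^{1/2}(T(T+K))^{3/4}\ll X^{1/4+\eps}T_1 .
\]
For the part $d>T_1$, we stay on $\Re s=1/2$. There the integral of the square of the $d$-sum is $O(X^\eps)$, and each range contributes
\[
 \ll X^{1/2+\eps}\Big(T^{-2}\int_{-T}^T|L(1/2+it,\phi\times\phi)|^2\dd t\Big)^{1/2}.
\]
By Lemma \ref{lem:mv}, the expression in parentheses is $O(X^\eps(1+K/T))$, and its sum over $\cH(K)$ is $O(X^\eps K^2)$. This proves the proposition. \qed

\subsection{Unbalanced factorizations}

We prove Proposition \ref{prop:S}\,(i). Put $M=Y/L=Th$. At a negligible cost we insert fixed smooth cutoffs $\omega_1(m/M)$ and $\omega_1(\ell m/Y)$, where $\omega_1=1$ on $[1/4,4]$. On the line $1/2+it$, the Mellin transform of $\omega_1(x)\check\psi(T(1-x))$ is $O(1/T)$, and it is $O_j((T+|t|)^{-j})$ unless $t\asymp T$. So, up to a negligible error,
\[
 S_\phi\ll\frac{Y^{1/2}}T\int_{t\asymp T}\Big|\sum_\ell\frac{\omega(\ell/L)}{\ell^{1/2+it}}\Big|\,\Big|\sum_m\frac{A_\phi(m)\omega_1(m/M)}{m^{1/2+it}}\Big|\dd t .
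\]
If $L>T^{1+\eps}$, the $\ell$-sum is negligible by Poisson summation. Otherwise the integral of its square is $O(T^{1+\eps})$.

The integral of the square of the $m$-sum is $O(T^\eps(T+M))$. We may also write this sum as $\frac1{2\pi i}\int\tilde\omega_1(s)M^sL(1/2+it+s,\Sym^2\phi)\dd s$ and apply the functional equation. The conductor is $O(T^3)$, so the dual terms with $m>T^{3+\eps}/M$ are negligible. For the other terms we integrate on $\Re s=0$, where the quotient of gamma factors has modulus $1$. This gives the alternative bound $O(T^\eps(T+T^3/M))$. The Cauchy--Schwarz inequality completes the proof. \qed

\section{Balanced factorizations}\label{sec:balanced}

We now prove Proposition \ref{prop:S}\,(ii). We may assume that $T$ is large.

\subsection{The sum as a period}

Let $\psi_1=\psi+\psi'/(2\pi iT)$, so that $(1-z/T)\check\psi(z)=\check\psi_1(z)$. Substituting $\tau=Y/(T\ell w)$ in the integral defining $\check\psi_1$, we get
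\begin{equation}\label{eq:S}
 S_\phi=T\sum_{\ell,m}\frac{A_\phi(m)}m\int\overline{\Omega(\ell,w)}\,e\Big(\frac{Y/\ell-m}w\Big)\dd w,\qquad \overline{\Omega(\ell,w)}=\omega(\ell/L)\tau^2\psi_1(\tau).
\end{equation}
The weight $\Omega$ is an inert function of $(\ell/L,w/h)$. The integral in \eqref{eq:S} decays rapidly in $T(1-\ell m/Y)$.

Choose $U\ge0$ supported in $[-1,1]$ with integral $1$, and a real $U_1\in C_c^\infty(\R)$ equal to $1$ on $[-2,2]$. For a large absolute constant $C_0$, let $\cY$ be the set of $y=(y_1,y_2)$ with $y_1h^*,\,y_2h\in[C_0^{-1},C_0]$. Put $\dd^\times y=\dd y_1\dd y_2/(y_1y_2)$. Choose $U_0=1$ on $[-C_0^2,C_0^2]$, and define $F_\phi$ by \eqref{eq:vector}. Write
\[
 n=n(\xi,\theta,x)=\begin{pmatrix}1&\xi&x\\0&1&\theta\\0&0&1\end{pmatrix},\qquad a(y)=(y_1y_2^2)^{-1/3}\diag(y_1y_2,y_2,1).
\]
We define
\[
 b(w;y)=\sum_\ell\Omega(\ell,w)\,e\Big(-\frac Y{\ell w}\Big)U_1\Big(\nu\log\frac{Yy_1}{\ell w^3y_2}\Big),
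\]
and, with $\hat b$ the Fourier transform in $w$,
\begin{equation}\label{eq:beta}
 \beta(n,y)=\sum_{j\in\Z}e(x+j\theta)\,b(j+\xi;y)=\sum_{j\in\Z}e(x+(j-\theta)\xi)\,\hat b(j-\theta;y).
\end{equation}
The second equality is Poisson summation. The function $\beta$ is left invariant under $N(\Z)$, and it does not depend on $\phi$. Set
\[
 P_\phi=\int_{\cY}\int_{N(\Z)\backslash N}F_\phi(na(y))\overline{\beta(n,y)}\,\dd n\,\dd^\times y .
\]

Insert \eqref{eq:four}. The $x$-integral selects $m_1=1$ and those $\gamma$ with bottom row $(1,j)$. The support of $\cW$ then forces $\gamma=\left(\begin{smallmatrix}0&-1\\1&j\end{smallmatrix}\right)$. With $m=m_2$ and $w=j+\xi$, the corresponding value of the Whittaker function is $e(x+j\theta)$ times \eqref{eq:vector} at
\[
 \begin{pmatrix}0&-my_2\\y_1y_2&wy_2\end{pmatrix}=\begin{pmatrix}1&-m/w\\0&1\end{pmatrix}\begin{pmatrix}my_1y_2/w&0\\y_1y_2&wy_2\end{pmatrix}.
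\]
Since $\nu^3\le T$, the factor $U_0$ equals $1$. Integrating over $\theta$ and unfolding the $\xi$-integral, we get
\[
 P_\phi=\sum_m\frac{A_\phi(m)}m\int_{\cY}\int e\Big(-\frac mw\Big)U(\log wy_2)\,U\Big(\nu\log\frac{my_1}{w^3y_2}\Big)\overline{b(w;y)}\,\dd w\,\dd^\times y .
\]
For the $\ell$-th term of $b$, the $y$-integral equals $\nu^{-1}\int U(s)U_1(s+\nu\log(Y/\ell m))\dd s$, because $C_0$ is large. This does not depend on $w$, and it equals $1/\nu$ when $|\log(Y/\ell m)|\le1/\nu$. The other pairs $(\ell,m)$ contribute negligibly, both here and in \eqref{eq:S}. Hence, up to a negligible error,
\begin{equation}\label{eq:SP}
 S_\phi=T\nu P_\phi .
\end{equation}

\begin{lemma}\label{lem:b}
Put $\mathcal M=Lh/\nu$. For $\delta\gg\nu/h^*$ we have
\[
 \int_{\cY}\int|b(w;y)|^2\cN_{Q,\delta}(w)\,\dd w\,\dd^\times y\ll T^\eps\mathcal M\big(Q^2\delta+Q/\sqrt{h^*}\big).
\]
The same holds with $b$ and $h^*$ replaced by $\hat b$ and $h$. Also $\int_{\cY}\int|b|^2\,\dd w\,\dd^\times y\ll T^\eps\mathcal M$.
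\end{lemma}

\begin{proof}
We open $U_1$ by Fourier inversion and apply Plancherel's theorem in $\log y_1$. This reduces the first two claims to bounds for $\nu^{-1}\int|b_u|^2\cN_{Q,\delta}$ and $\nu^{-1}\int|\hat b_u|^2\cN_{Q,\delta}$, where $|u|\le\nu T^\eps$ and
\[
 b_u(w)=\sum_\ell\Omega(\ell,w)(\ell w^3)^{-iu}e(-Y/\ell w).
\]
The summand is a wave of size $(L,h)$ and type $(-1,-1)$. By Lemma \ref{lem:wave}, its Fourier transform in $w$ is $hT^{-1/2}$ times a wave of size $(L,h^*)$ and type $(-1/2,1/2)$. If $L>T^{1/2}$, we then apply Poisson summation in $\ell$ and Lemma \ref{lem:wave} to either sum. This replaces $L$ by $T/L$, introduces a factor $LT^{-1/2}$, and changes the types to $(1/2,-1/2)$ and $(1/3,1/3)$.

In every case we obtain, up to a negligible error, $c\sum_rf(r,\pm w)$ for a wave $f$ of size $(R,H)$ with $R\le T^{1/2}$ and $c^2RH=Lh$. Here $H=h$ for $b_u$, and $H=h^*$ for $\hat b_u$. Lemma \ref{lem:farey} applies since $\nu\ge T^{1/4}$. The last claim follows from the first with $Q=1$ and $\delta=\nu$.
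\end{proof}

\subsection{The Poincar\'e series}

Let $\epsilon_0>0$ be a constant, small in terms of $C_0$. For $z\in[0,\epsilon_0]^3$ put $\bar n(z)=e^{z_1\sD_1}e^{z_2\sD_2}e^{z_3\sD_3}$. The element $\sD_3$ commutes with $\sD_1$ and $\sD_2$, and $[\sD_1,\sD_2]=\nu^{-2}\sD_3$. We apply the identity
\[
 \epsilon_0\Psi(0)=\int_0^{\epsilon_0}\big(\Psi(t)-(\epsilon_0-t)\Psi'(t)\big)\dd t
\]
in each $z_j$, and obtain
\[
 F_\phi(g)=\sum_{\sD}\int_{[0,\epsilon_0]^3} k_{\sD}(z)(\sD F_\phi)(g\bar n(z))\dd z .
\]
Here $\sD$ runs over the products in Lemma \ref{lem:vector}, and the real functions $k_\sD\ll1$ do not depend on $\phi$ or $g$.

Let $\mathcal S$ be the set of all $g=na(y)\bar n(z)$ with $n\in N$, $y\in\cY$ and $z\in[0,\epsilon_0]^3$. On this set, Haar measure is $\dd g=\nu^{-8}(y_1y_2)^{-2}\dd n\,\dd^\times y\,\dd z$. For each $\sD$ define
\[
 f(g)=\nu^8(y_1y_2)^2k_\sD(z)\beta(n,y)\mathbf 1_{\mathcal S}(g),\qquad \mathcal P_\sD(g)=\sum_{\gamma\in N(\Z)\backslash\Gamma}f(\gamma g).
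\]
By unfolding, $P_\phi=\sum_\sD\langle\sD F_\phi,\mathcal P_\sD\rangle$. We shall prove that
\begin{equation}\label{eq:P}
 \|\mathcal P_\sD\|^2\ll T^{-2+\eps}\nu^8\mathcal M .
\end{equation}
For fixed $\sD$ the functions $\sD F_\phi$ are pairwise orthogonal, as they lie in distinct cuspidal representations. So \eqref{eq:SP}, Bessel's inequality, Lemma \ref{lem:vector} and \eqref{eq:P} give
\[
 \sum_{\phi\in\cH(\nu)}|S_\phi|^2\ll T^\eps(T\nu)^2\,\nu^{-4}\,T^{-2}\nu^8\mathcal M=T^\eps\nu^5Lh=Y\nu^5T^{-1+\eps},
\]
which is Proposition \ref{prop:S}\,(ii).

It remains to prove \eqref{eq:P}. We have
\begin{equation}\label{eq:gram}
 \|\mathcal P_\sD\|^2=\int_{N(\Z)\backslash G}\ \sum_{\gamma\in N(\Z)\backslash\Gamma}f(\gamma g)\overline{f(g)}\,\dd g .
\end{equation}
By Lemma \ref{lem:b}, the identity coset contributes $O(T^{-2+\eps}\nu^8\mathcal M)$.

A coset $N(\Z)\gamma$ is determined by the last row $\mathbf c=(c_1,c_2,c_3)$ of $\gamma$ and the first column $\mathbf d=(d_1,d_2,d_3)^t$ of $\gamma^{-1}$; see \cite{BFG}. These are primitive vectors with $\mathbf c\,\mathbf d=0$. Suppose that $g=na(y)\bar n(z)$ and $\gamma g$ both lie in $\mathcal S$. Then $\gamma na(y)=n'a(y')u$ with $n'\in N$, $y'\in\cY$ and a lower unipotent matrix $u$ satisfying
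\[
 u_{21},\ u_{32}\ll\epsilon_0\nu^{-2},\qquad u_{31},\ u_{21}-u_{32}\ll\epsilon_0\nu^{-3}.
\]
Write $\mathbf cn=(c_1,c_2',c_3')$ and $n^{-1}\mathbf d=(d_1',d_2',d_3)^t$, so that
\begin{align*}
 c_2'&=c_1\xi+c_2,& c_3'&=c_1x+c_2\theta+c_3,\\
 d_2'&=d_2-\theta d_3,& d_1'&=d_1-\xi d_2+(\xi\theta-x)d_3 .
\end{align*}
We compare the last rows of the two sides, and the first columns of their inverses. This shows that $c_3'$ and $d_1'$ are positive and $\asymp1$, and that
\begin{equation}\label{eq:rel}
\begin{aligned}
 c_1y_1y_2&=c_3'u_{31},& c_2'y_2&=c_3'u_{32},\\
 d_3y_1y_2&=d_1'(u_{21}u_{32}-u_{31}),\qquad& d_2'y_1&=-d_1'u_{21}.
\end{aligned}
\end{equation}
Put $D=T/\nu^3$, so that $1\le D\le T^{1/4}$. Then $c_1,d_3\ll D$, and
\begin{equation}\label{eq:inc}
 c_1d_1'+c_3'd_3=-c_2'd_2'\ll\epsilon_0^2T\nu^{-4}\le\epsilon_0^2 .
\end{equation}
Since $\epsilon_0$ is small, either $c_1=d_3=0$, or both are nonzero and $|c_1|\asymp|d_3|$.

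\subsection{The parabolic terms}

Suppose that $c_1=d_3=0$. Then $c_2d_2=0$, and $c_2=d_2=0$ gives the identity coset.

If $d_2\ne0$, then $\mathbf c=(0,0,1)$, and we may take $\gamma=\diag(\gamma_0,1)$ with $\gamma_0\in\SL_2(\Z)$. The $j$-th term of the first series in \eqref{eq:beta} transforms under left multiplication by $n(0,t_2,t_1)$ by the character $e(t_1+jt_2)$. Integrate in \eqref{eq:gram} over this subgroup first. The $j$-th term of $\overline{f(g)}$ survives only if $(1,j)\gamma_0^{-1}$ has first entry $1$, that is, $d_1+jd_2=1$. Then $d_1'=1-d_2(j+\xi)$. But $j+\xi\asymp h\ge T^\eta$ on the support of $b$, which contradicts $d_1'\asymp1$. So these cosets contribute nothing.

If $c_2\ne0$, then $\mathbf d=(1,0,0)^t$, and we may take $\gamma=\diag(1,\gamma_0)$. The $j$-th term of the second series in \eqref{eq:beta} transforms under $n(t_2,0,t_1)$ by $e(t_1+jt_2)$. In the same way, it survives only if $c_2j+c_3=1$. Then $c_3'=1-c_2(j-\theta)$, so $j-\theta\ll1$. The phase of $b$ has derivative $\asymp h^*\ge T^\eta$, so $\hat b(j-\theta;y)$ is negligible by integration by parts. Hence these cosets contribute negligibly.

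\subsection{The generic terms}\label{sec:generic}

The set of $\gamma$ with $c_1d_3\ne0$ is stable under inversion. By the inequality $2|f(\gamma g)f(g)|\le|f(\gamma g)|^2+|f(g)|^2$ and symmetry, its contribution to \eqref{eq:gram} is at most
\begin{equation}\label{eq:gen}
 \int_{N(\Z)\backslash G}|f(g)|^2\mathcal E(g)\dd g,
\end{equation}
where $\mathcal E(g)$ is the number of such cosets with $\gamma g\in\mathcal S$. Note that $|f|$ does not depend on $x$.

Consider a dyadic range $|c_1|,|d_3|\asymp C\ll D$, and put $\varrho=D/C$. Write $-c_2/c_1=v/k$ and $d_2/d_3=v'/k'$ in lowest terms, so that $k,k'\ll C$. Put
\[
 \xi_0=\xi-\frac vk=\frac{c_2'}{c_1},\qquad \theta_0=\theta-\frac{v'}{k'}=-\frac{d_2'}{d_3}.
\]
By \eqref{eq:rel} and \eqref{eq:inc},
\[
 \xi_0y_2+\theta_0y_1=\frac{c_3'}{c_1}(u_{32}-u_{21})-\frac{c_2'd_2'}{c_1d_3}u_{21}\ll\frac1{\nu^3C}+\frac T{\nu^6C^2}.
\]
Together with \eqref{eq:rel}, this gives
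\begin{equation}\label{eq:region}
 \xi_0\ll\frac{\varrho\nu}{h^*},\qquad\theta_0\ll\frac{\varrho\nu}h,\qquad\xi_0y_2+\theta_0y_1\ll\frac{\varrho^2}T .
\end{equation}

\subsubsection{Cosets with given fractions}

We identify $(c_3,d_1)$ with $(c_3+c_1,d_1-d_3)$. We claim that the number of classes of pairs $(\mathbf c,\mathbf d)$ with given $v/k$ and $v'/k'$ is $O(T^\eps C^2/(kk'))$.

Write $|c_1|=tm_1k$ and $|d_3|=tm_2k'$ with $(m_1,m_2)=1$. Then $tm_1$ divides $c_1$ and $c_2$, and it is coprime to $c_3$. So $\mathbf c\,\mathbf d=0$ gives $tm_1\mid d_3$, that is, $m_1\mid k'$. Similarly $m_2\mid k$. Hence $(c_1,d_3)=tm_1m_2m_0$, where $m_0=(k/m_2,k'/m_1)$. The equation $c_1d_1+c_3d_3=-c_2d_2$ has at most $(c_1,d_3)$ classes of solutions $(c_3,d_1)$. It has none unless $(c_1,d_3)$ divides $|c_2d_2|=t^2m_1m_2|vv'|$, which forces $m_0\mid t$. Finally $t\le t_0$, where $t_0\ll\min(C/(m_1k),C/(m_2k'))$. For given $m_1,m_2$ the count is therefore
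\[
 \ll\sum_{t\le t_0,\ m_0\mid t}tm_1m_2m_0\le t_0^2m_1m_2\ll\frac{C^2}{kk'}.
\]
Summing over the divisors $m_1\mid k'$ and $m_2\mid k$ proves the claim.

For each class, the condition $c_3'\asymp1$ contributes $O(1/C)$ to $\int_0^1\mathcal E\,\dd x$. So \eqref{eq:gen} is $O(T^{-2+\eps}\nu^8\max\mathcal I)$, where
\[
 \mathcal I=\frac C{Q_1Q_2}\int_{\cY}\int_0^1\!\!\int_0^1|\beta|^2\,\#\Big\{\Big(\frac vk,\frac{v'}{k'}\Big):k\le Q_1,\ k'\le Q_2,\ \eqref{eq:region}\text{ holds}\Big\}\dd\xi\,\dd\theta\,\dd^\times y,
\]
and the maximum is over $1\le Q_1,Q_2\ll C\ll D$.

\subsubsection{Proof of \eqref{eq:P}}

It suffices to show that $\mathcal I\ll T^\eps\mathcal M$. Suppose first that $Q_2^2h^*\ge Q_1^2h$. Given $\xi$, $\theta$, $y$ and $v/k$, the last condition in \eqref{eq:region} puts $v'/k'$ in an interval of length $O(\varrho^2/h)$. So the number of pairs is
\[
 \ll(1+Q_2^2\varrho^2/h)\,\cN_{Q_1,\delta}(\xi),\qquad\text{with }\delta\asymp\varrho\nu/h^*.
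\]
We apply Parseval's identity in $\theta$ to the first series in \eqref{eq:beta}, and then Lemma \ref{lem:b}. Using $C\varrho=D$ and $Q_1,Q_2\ll C$, we get
\begin{align*}
 \frac{\mathcal I}{T^\eps\mathcal M}&\ll\frac C{Q_1Q_2}\Big(1+\frac{Q_2^2\varrho^2}h\Big)\Big(\frac{Q_1^2\varrho\nu}{h^*}+\frac{Q_1}{\sqrt{h^*}}\Big)\\
 &\ll\frac{D\nu Q_1}{Q_2h^*}+\frac{D^3\nu}T+\frac D{Q_2\sqrt{h^*}}+\frac{D^2}{\sqrt{Th}}.
\end{align*}
Our assumption gives $Q_2h^*/Q_1\ge T^{1/2}$, and hence $Q_2\sqrt{h^*}\ge T^{1/4}$. Also $D\le T^{1/4}$ and $D\nu=T/\nu^2\le T^{1/2}$. So each of the four terms is at most $1$.

If $Q_2^2h^*<Q_1^2h$, we interchange $(\xi,Q_1,h^*)$ with $(\theta,Q_2,h)$. The conditions \eqref{eq:region} are symmetric, and the same argument applies with the second series in \eqref{eq:beta} and the bound for $\hat b$ in Lemma \ref{lem:b}. This proves \eqref{eq:P}, and with it Proposition \ref{prop:S}. \qed

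\end{document}
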